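\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\usepackage[most]{tcolorbox}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Sp{\mathbb{S}^{d-1}}
\newcommand\cX{\mathcal{X}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{hyp}{Hypothesis}

\title{Weyl's law fails for the scattering resonances of smooth potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In every odd dimension $d\geq 3$, we prove that there are smooth, compactly supported, non-negative potentials for which the number of scattering resonances in a disk of radius $r$, divided by $r^d$, has no limit. Thus the Weyl law for resonances, which always holds on the line, does not extend to higher dimension. The failure is generic, in the sense of Baire, among the potentials supported in an explicit star-shaped set. As a consequence, every smooth real potential with compact support is a limit of counterexamples.
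\end{abstract}

\section{Introduction}

\subsection{Weyl asymptotics for resonances}

Let $d$ be odd, and let $V$ be a bounded real function on $\R^d$ with compact support. The resolvent
$$R_V(\lambda)=(-\Delta+V-\lambda^2)^{-1}: L^2_{\mathrm{comp}}(\R^d)\longrightarrow L^2_{\mathrm{loc}}(\R^d),$$
first defined for large $\Im\lambda$, continues meromorphically to $\C$. Its poles are the \emph{scattering resonances} of $V$. They describe how waves oscillate and decay near the potential, as eigenvalues describe the oscillations in a closed cavity. The book \cite{DZ} and the survey \cite{Zw17} give accounts of the theory.

Let $N_V(r)$ be the number of resonances of modulus at most $r$, counted with multiplicity. When $d=1$, the ratio $N_V(r)/r$ tends to $2/\pi$ times the length of the convex hull of the support of $V$, see \cite{Re,Zw87,Fr}. When $d\geq3$, Zworski \cite{Zw89a} proved that $N_V(r)\leq C_Vr^d$ for $r\geq1$. The following question has remained open since then:
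\begin{equation}\label{eq:Q}
\text{Does $N_V(r)/r^d$ have a limit as $r\to+\infty$?}
\end{equation}
It is recalled, as background, in \cite[\S1.1]{In}. We will show that the answer is no.

\subsection{Positive results in higher dimension}

\paragraph{Radial potentials}
The limit exists for radial potentials which are sufficiently regular in a ball and jump at its boundary \cite{Zw89b}. Stefanov \cite{St} computed it, and showed that the same constant gives an upper bound, in an integrated sense, for all potentials supported in that ball.

\paragraph{Generic potentials}
Christiansen \cite{Ch05} brought plurisubharmonic functions into the subject. Christiansen and Hislop \cite{CH} deduced that $N_V$ has order of growth $d$ for a Baire generic potential. In a holomorphic family of potentials supported in a ball, and containing a radial potential as above, Dinh and Vu \cite{DV} proved that the limit in (\ref{eq:Q}) exists outside a pluripolar set of parameters; see also \cite{Ch12}. Recent work of Cunningham \cite{Cu} shows that generic potentials attain the maximal density of resonances, in even dimensions as well.

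Complex potentials may have no resonances at all \cite{Ch06}, in which case the limit is zero. We do not know of an earlier example where the limit fails to exist.

\subsection{Potentials supported near two hyperplanes}

From now on, $d\geq3$ is odd. If $K\subset\R^d$ is compact, we denote by $\mathcal V(K)$ the Fr\'echet space of smooth real functions on $\R^d$ supported in $K$, and by $\mathcal V^+(K)$ the closed subset of non-negative ones. Both are Baire spaces. For $0<w\leq 1/10$, set
$$\Sigma_w=\{\omega\in\Sp:\ \min(|\omega_1|,|\omega_2|)\leq w\},\qquad
K_w=\{t\omega:\ 0\leq t\leq1,\ \omega\in\Sigma_w\}\cup\overline{B}(0,w).$$
This set consists of two thin perpendicular plates, and a small ball at their centre.

\paragraph{Our main result}\mbox{}

\begin{tcolorbox}
\begin{theorem}\label{th:main}
There exist $w_0,c>0$, depending only on $d$, with the following property. If $0<w\leq w_0$, the potentials $V$ such that
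$$\limsup_{r\to+\infty}\frac{N_V(r)}{r^d}-\liminf_{r\to+\infty}\frac{N_V(r)}{r^d}\geq cw^3$$
form a residual subset of $\mathcal V(K_w)$. The same is true in $\mathcal V^+(K_w)$.
\end{theorem}

\begin{corollary}\label{cor}
Every real $V_0\in C_c^\infty(\R^d)$ is a limit in $C_c^\infty(\R^d)$ of real potentials $V$ for which $N_V(r)/r^d$ has no limit. If $V_0\geq0$, they may be taken non-negative.
\end{corollary}
\end{tcolorbox}

The set $K_w$ is not convex, and our proof uses this. We do not decide whether (\ref{eq:Q}) can fail for a potential which is positive in a ball and zero outside it. Nor do we settle the conjectured lower bound $N_V(r)\geq c_Vr^d$.

\paragraph{Two competing mechanisms}
Here is an informal description of the proof. Suppose first that $V$ is polynomial in $|x|$ along each ray, except near the origin and near the rim of the plates. Complex scaling then applies across the plates, and pushes the spectrum away from the real axis. The only defect comes from the rim and the origin, and it has a small trace. Such potentials, which are dense, have few resonances near the real axis.

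Now place about $r^{d-1}$ point scatterers on each plate. They send waves of frequency $r$ back and forth between the plates. Their strength can be exponentially small, because outgoing waves grow exponentially when the frequency is complex. This makes the scattering determinant as large as $e^{cr^d}$ in a region where it was much smaller.

Finally, a typical point of the segment joining these two potentials has a determinant which is nearly as large as the larger of the two, at most frequencies. By Jensen's formula, it has more resonances. The two mechanisms can alternate along a sequence of scales, and Baire's theorem takes care of this.

\paragraph{Relation to other works}
Our treatment of the rim as a small defect is in the spirit of Ingremeau's study of large quantum graphs with few leads \cite{In}, which builds on methods of Sj\"ostrand. There, a system is compared with a reference system through a defect whose trace norm is small relative to the number of degrees of freedom. Jensen's formula and Harnack's inequality, applied to determinants, turn this into information on resonances. Here, the rim of the plates plays the part of the leads, and the count comes from a trace bound. We also use a comparison in trace norm, in which the reference system is a finite bipartite network of point scatterers.

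Bounding the number of resonances by a phase space volume is an idea of Sj\"ostrand \cite{Sj90}. He also used potentials modelled on sums of Dirac masses to make determinants large \cite{Sj14}. The use of subharmonicity in the potential, and of Baire's theorem, comes from \cite{Ch05,CH}. Other borrowed tools are credited where they appear.

\paragraph{Organisation of the paper}
Section \ref{sec:gen} introduces the scattering determinant, and states a general criterion for the failure of Weyl's law. In section \ref{sec:plates}, we check this criterion for $K_w$, which gives Theorem \ref{th:main}. Section \ref{sec:tools} collects some complex analysis. The point scatterers are constructed in section \ref{sec:points}, and the criterion is proved in section \ref{sec:proof}.

\section{A general criterion}\label{sec:gen}

The letters $C,c$ denote positive constants depending only on $d$. Other dependences are shown by subscripts, and $C_V$ may also depend on $w$. We write $\|\cdot\|_1$ for the trace norm. All potentials are supported in the closed unit ball $\mathbb B$.

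\subsection{The scattering determinant}

The following facts can be found in \cite[Chapter 3]{DZ}. The multiplicity of a resonance $\lambda_0\neq0$ is the rank of $\oint_{\lambda_0}R_V(\lambda)\,2\lambda\,d\lambda$. For $x\neq y$, the kernel of the free resolvent satisfies
\begin{align}
R_0(\lambda,x,y)&=e^{i\lambda|x-y|}\,|x-y|^{2-d}\,Q_d(\lambda|x-y|),\label{eq:kernel}\\
R_0(-\lambda,x,y)-R_0(\lambda,x,y)&=a_d\lambda^{d-2}\int_{\Sp}e^{i\lambda\omega\cdot(x-y)}\,d\omega,\label{eq:stone}
\end{align}
where $Q_d$ is a polynomial of degree $(d-3)/2$ and $a_d=(2\pi)^{1-d}/(2i)$. As an operator on $L^2(\mathbb B)$, $R_0(\lambda)$ has norm at most $C/|\lambda|$ when $\Im\lambda\geq-1$. The scattering matrix acts on $L^2(\Sp)$, and is given by
\begin{equation}\label{eq:S}
S_V(\lambda)=\mathrm{Id}+a_d\lambda^{d-2}E_-(\lambda)T_V(\lambda)E_+(\lambda),\qquad T_V(\lambda)=(\mathrm{Id}+VR_0(\lambda))^{-1}V.
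\end{equation}
Here $E_+:L^2(\Sp)\to L^2(\mathbb B)$ and $E_-:L^2(\mathbb B)\to L^2(\Sp)$ have kernels $e^{\pm i\lambda x\cdot\omega}$.

We allow $V$ to be complex in (\ref{eq:S}). There is $r_*\geq2$, depending only on $d$, such that if
\begin{equation}\label{eq:range}
|\lambda|\geq r_*,\qquad \Im\lambda\geq-1,\qquad \|V\|_\infty\leq2|\lambda|^{1/2},
\end{equation}
then the Neumann series for $T_V$ converges, and
\begin{equation}\label{eq:born}
\|T_V\|\leq2\|V\|_\infty,\qquad\|T_V-V\|\leq\|V\|_\infty^2.
\end{equation}
Since $E_\pm$ are Hilbert--Schmidt, $s_V(\lambda):=\det S_V(\lambda)$ is defined and holomorphic in $(\lambda,V)$ in this range.

When $V$ is real, $S_V$ is unitary on the real axis, and only finitely many resonances satisfy $\Im\lambda\geq0$. Outside a bounded set, the zeros of $s_V$ in the upper half-plane are the complex conjugates of the resonances, with the same multiplicities.

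\begin{lemma}\label{lem:apriori}
If (\ref{eq:range}) holds and $\Im\lambda\geq0$, then
\begin{equation}\label{eq:apriori}
\log|s_V(\lambda)|\leq C|\lambda|^{d-1}(\Im\lambda+\log|\lambda|).
\end{equation}
If $V$ is real, then $|s_V'(x)|\leq C_V|x|^{d-2}$ for real $x$ with $|x|$ large.
\end{lemma}

\begin{proof}
We have $\|E_\pm\|\leq Ce^{\Im\lambda}$, so the singular values $\sigma_j$ of $S_V-\mathrm{Id}$ are at most $C|\lambda|^de^{2\Im\lambda}$. Let $L\geq8|\lambda|$ be an integer, and truncate the exponential series of $e^{i\lambda x\cdot\omega}$ at degree $L$. This changes $E_+$ by at most $Ce^{-L}$ in norm, and gives an operator of rank at most $CL^{d-1}$. Hence $\sigma_j\leq C|\lambda|^de^{|\lambda|-L}$ for $j>CL^{d-1}$. The $\sigma_j$ with $j>C|\lambda|^{d-1}$ therefore have a bounded sum, and (\ref{eq:apriori}) follows from $|s_V|\leq\prod(1+\sigma_j)$.

For $|\Im\lambda|\leq1$ and $|\lambda|$ large, we have $\|S_V-\mathrm{Id}\|_1\leq C_V|\lambda|^{d-2}$. By Cauchy's inequality, the same bound holds for $\|S_V'\|_1$ on the real axis. We conclude by unitarity, since $s_V'=s_V\operatorname{tr}(S_V^{-1}S_V')$.
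\end{proof}

\subsection{Statement of the criterion}

Let $p_A=(0,\frac12,0,\dots,0)$, $p_B=(\frac12,0,\dots,0)$ and $\ell=|p_A-p_B|=1/\sqrt2$. We fix two small disks of dimension $d-1$:
$$A=\{x:\ x_1=0,\ |x-p_A|\leq\ell/100\},\qquad B=\{x:\ x_2=0,\ |x-p_B|\leq\ell/100\}.$$
Let $K\subset\mathbb B$ be a compact set containing a neighbourhood of $A\cup B$. Let $\cX$ be either $\mathcal V(K)$ or $\mathcal V^+(K)$, and let $\nu>0$ and $0<\vartheta\leq1$.

\begin{tcolorbox}
\begin{hyp}[\textbf{Few resonances}]\label{hyp}
There is a dense set $\mathcal D\subset\cX$ such that, for every $V\in\mathcal D$ and all $r\geq r_0(V)$, the potential $V$ has at most $\nu r^d$ resonances, counted with multiplicity, in
$$\Lambda_{r,\vartheta}=\{\lambda:\ r\leq|\lambda|\leq3r,\ -\vartheta/2\leq\arg\lambda\leq0\}.$$
\end{hyp}
\end{tcolorbox}

It is essential that $\nu$ and $\vartheta$ do not depend on $V$. No uniformity is required of $r_0(V)$.

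\begin{tcolorbox}
\begin{theorem}\label{th:crit}
There exist $\nu_0,c>0$, depending only on $d$, such that if Hypothesis \ref{hyp} holds with $\nu\leq\nu_0$, then
$$\limsup_{r\to+\infty}\frac{N_V(r)}{r^d}-\liminf_{r\to+\infty}\frac{N_V(r)}{r^d}\geq c\vartheta^3$$
for all $V$ in a residual subset of $\cX$.
\end{theorem}
\end{tcolorbox}

The main ingredient is the following construction, carried out in section \ref{sec:points}.

\begin{tcolorbox}
\begin{proposition}\label{prop:points}
There exists $c_0>0$, depending only on $d$, with the following property. Let $0<h\leq1/16$, let $r\geq r_1(h)$ and let $\mu\in[3r/2,5r/2]$. Then there are a point $\lambda_0$ and a smooth real potential $W$, supported within distance $1/r$ of $A\cup B$, such that
$$|\lambda_0-\mu|=hr,\qquad\Im\lambda_0\geq hr/2,\qquad\log|s_W(\lambda_0)|\geq c_0hr^d,$$
and $\|W\|_{C^k}\leq C_{k,h}\,e^{-hr/4}$ for every $k$.
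\end{proposition}
\end{tcolorbox}

\section{Radially polynomial potentials and their resonances}\label{sec:plates}

We say that $V\in\mathcal V(K_w)$ is \emph{radially polynomial} if there are finitely many functions $b_j\in C^\infty(\Sp)$ such that
$$V(t\omega)=\sum_jb_j(\omega)t^j\qquad\text{for }2w\leq t\leq1-w,\ \omega\in\Sp.$$

\begin{lemma}\label{lem:dense}
Radially polynomial potentials are dense in $\mathcal V(K_w)$, and the non-negative ones are dense in $\mathcal V^+(K_w)$.
\end{lemma}

\begin{proof}
Let $V_n(t\omega)$ be the $n$-th Bernstein polynomial of $t\mapsto V(t\omega)$ on $[3w/2,1]$. It converges to $V$ with all derivatives in $(t,\omega)$. It vanishes for $\omega\notin\Sigma_w$, and is non-negative if $V$ is. Take $\varphi\in C_c^\infty((3w/2,1);[0,1])$ equal to one on $[2w,1-w]$. Then $\varphi(|x|)V_n+(1-\varphi(|x|))V$ is the required approximation.
\end{proof}

\begin{tcolorbox}
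\begin{proposition}\label{prop:few}
There exist $c_1,C_1>0$, depending only on $d$, with $c_1\leq1$ and the following property. If $V\in\mathcal V(K_w)$ is radially polynomial and $r$ is large enough, then $V$ has at most $C_1w^{1/2}r^d$ resonances in $\Lambda_{r,c_1w}$.
\end{proposition}
\end{tcolorbox}

\begin{proof}
We use the analytic distortion of Aguilar--Combes and Hunziker \cite{AC,Hu}.

\textbf{Step 1: The distorted operator.}
Set
$$Z=\overline B(0,2w)\cup\{x\in K_w:\ |x|\geq1-w\},\qquad\Omega=\{x:\ \operatorname{dist}(x,Z)\leq2w\}.$$
The part of $\Omega$ near the unit sphere has width $O(w)$ in two directions, so
\begin{equation}\label{eq:vol}
|\Omega|\leq Cw^2.
\end{equation}
Choose $\chi\in C^\infty(\R^d;[0,1])$ vanishing where $\operatorname{dist}(x,Z)\leq w$, equal to one outside $\Omega$, and such that $|\nabla\chi|\leq C/w$. For $\tau\in\C$ with $|\tau|<2c_1w$, where $c_1\leq1/8$ will be taken small, put
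$$\Phi_\tau(x)=e^{\tau\chi(x)}x,\qquad J_\tau=\det d\Phi_\tau,\qquad\mathsf g_\tau=(d\Phi_\tau^{T}\,d\Phi_\tau)^{-1}.$$
Since $d\Phi_\tau=e^{\tau\chi}(\mathrm{Id}+\tau\,x\otimes\nabla\chi)$, we have
\begin{equation}\label{eq:metric}
|J_\tau-1|+\|\mathsf g_\tau-\mathrm{Id}\|\leq C|\tau|/w,\qquad\mathsf g_\tau=e^{-2\tau}\mathrm{Id}\ \text{ outside }\Omega.
\end{equation}

Define $V_\tau(t\omega)=\sum_jb_j(\omega)(e^{\tau\chi(t\omega)}t)^j$ for $2w\leq t\leq1-w$, and $V_\tau=V$ elsewhere. Near each point of the spheres $t=2w$ and $t=1-w$, either $\chi$ vanishes, or $V$ and all the $b_j$ do. So $V_\tau$ is smooth, compactly supported and holomorphic in $\tau$.

For real $\tau$, the map $\Phi_\tau$ is a diffeomorphism which preserves each ray, and $V_\tau=V\circ\Phi_\tau$. Indeed, if $\chi(x)\neq0$, the segment $[x,\Phi_\tau(x)]$ does not meet $Z$. It therefore lies either in the shell $2w<t<1-w$, or on a part of the ray where $V$ and $V_\tau$ vanish. Conjugating $-\Delta+V$ by the unitary map $f\mapsto f_\tau:=J_\tau^{1/2}f\circ\Phi_\tau$ gives
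$$P_\tau=-\nabla\cdot\mathsf g_\tau\nabla+q_\tau+V_\tau,\qquad q_\tau=J_\tau^{-1/2}\,\nabla\cdot\mathsf g_\tau\nabla J_\tau^{1/2}\in C_c^\infty(\R^d).$$
This formula defines a holomorphic family of operators $H^2\to L^2$ for $|\tau|<2c_1w$.

Let $k=d+3$. We choose $c_1$ so small that $|J_\tau-1|\leq1/2$, and that $\mathsf g_\tau$ and its tensor power $\mathsf g_\tau^{\otimes k}$ are within $1/4$ of the identity. Set $\vartheta=c_1w$ and $P=P_{i\vartheta}$. The operator $P$ is elliptic, and equals $-e^{-2i\vartheta}\Delta$ outside a compact set. Hence $P-\zeta$ is Fredholm for $\zeta\notin e^{-2i\vartheta}[0,\infty)$. It is invertible for large negative $\zeta$, so the spectrum of $P$ is discrete outside this half-line.

\textbf{Step 2: Resonances are eigenvalues of $P$.}
Let $f,g$ be polynomials multiplied by $e^{-|x|^2}$. Then $f_\tau$ and $g_\tau$ are holomorphic in $\tau$, with values in $L^2$. For $\lambda$ large on the positive imaginary axis, the identity
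\begin{equation}\label{eq:AC}
\int g\,R_V(\lambda)f=\int g_\tau\,(P_\tau-\lambda^2)^{-1}f_\tau
\end{equation}
holds for real $\tau$, and hence for $\tau=i\vartheta$. The right-hand side is then meromorphic for $-\vartheta<\arg\lambda<\pi-\vartheta$. The left-hand side continues meromorphically to $\C$, by (\ref{eq:kernel}) and the formula
$$R_V=R_0-R_0VR_0+R_0VR_VVR_0.$$

Let $\lambda_0\in\Lambda_{r,\vartheta}$ be a resonance of multiplicity $n$. Write $\oint_{\lambda_0}R_V(\lambda)\,2\lambda\,d\lambda=\sum_{j=1}^nu_j\otimes v_j$, where $(u_j)$ and $(v_j)$ are linearly independent families. The last formula shows that these functions grow at most exponentially. Such a function vanishes if it is orthogonal to all our test functions, by completeness of the Hermite functions. So integrating (\ref{eq:AC}) against $2\lambda\,d\lambda$ around $\lambda_0$ gives a bilinear form of rank $n$ in $(f,g)$. This form factors through the spectral projector of $P$ at $\lambda_0^2$. Thus $\lambda_0^2$ is an eigenvalue of $P$ of algebraic multiplicity at least $n$.

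\textbf{Step 3: Concentration in $\Omega$.}
Let $\mathcal E$ be the sum of the generalized eigenspaces of $P$ for the eigenvalues $\lambda^2$ with $\lambda\in\Lambda_{r,\vartheta}$. It is a finite-dimensional subspace of $\bigcap_sH^s$, and we must bound $M=\dim\mathcal E$. As in \cite{FLLS}, we choose an orthonormal basis $e_1,\dots,e_M$ of $\mathcal E$ in which $P$ is triangular. Its diagonal entries $\zeta_j$ satisfy
$$\langle Pe_j,e_j\rangle=\zeta_j,\qquad\langle P^ke_j,e_j\rangle=\zeta_j^k,\qquad r^2\leq|\zeta_j|\leq9r^2,\qquad-\vartheta\leq\arg\zeta_j\leq0.$$

After $k$ integrations by parts, the leading term of $\langle P^kf,f\rangle$ is $\langle\mathsf g_{i\vartheta}^{\otimes k}\nabla^kf,\nabla^kf\rangle$. The other terms are bounded by $C_V\|f\|_{H^k}\|f\|_{H^{k-1}}$. So $\Re\langle P^kf,f\rangle\geq\frac12\|\nabla^kf\|^2-C_V\|f\|^2$, and for large $r$ we get
\begin{equation}\label{eq:Hk}
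\|\nabla^ke_j\|\leq2(3r)^k.
\end{equation}
On the other hand, (\ref{eq:metric}) gives
$$\Big|e^{2i\vartheta}\zeta_j-\|\nabla e_j\|^2\Big|\leq\frac{C\vartheta}{w}\|\nabla e_j\|^2_{L^2(\Omega)}+C_V.$$
Since $\Im(e^{2i\vartheta}\zeta_j)\geq r^2\sin\vartheta$, it follows that, for large $r$,
\begin{equation}\label{eq:mass}
\|\nabla e_j\|_{L^2(\Omega)}\geq cw^{1/2}r.
\end{equation}

\textbf{Step 4: A trace bound.}
Let $\Pi$ be the Fourier projector on $\{|\xi|\leq Lr\}$. By (\ref{eq:Hk}), we have $\|\nabla(\mathrm{Id}-\Pi)e_j\|\leq CL^{1-k}r$. Take $L=C'w^{-1/(2k-2)}$, with $C'$ so large that this is at most half of the right-hand side of (\ref{eq:mass}). Then
$$cMwr^2\leq\sum_{j=1}^M\|\mathbf 1_\Omega\nabla\Pi e_j\|^2\leq\|\mathbf 1_\Omega\nabla\Pi\|_{\mathrm{HS}}^2\leq C|\Omega|(Lr)^{d+2}.$$
As $2k-2=2(d+2)$, we have $L^{d+2}=Cw^{-1/2}$. Together with (\ref{eq:vol}), this gives $M\leq Cw^{1/2}r^d$.
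\end{proof}

\begin{proof}[Proof that Theorem \ref{th:crit} implies Theorem \ref{th:main} and Corollary \ref{cor}]
The set $K_w$ contains a neighbourhood of $A\cup B$. By Lemma \ref{lem:dense} and Proposition \ref{prop:few}, Hypothesis \ref{hyp} holds with $\nu=C_1w^{1/2}$ and $\vartheta=c_1w$. For $w$ small we have $\nu\leq\nu_0$, which proves Theorem \ref{th:main}.

Replacing $V$ by $t^2V(t\,\cdot)$ multiplies its resonances by $t$. To prove the corollary, we may thus assume that $V_0$ is supported in $B(0,w_0)\subset K_{w_0}$. It then follows from the density of residual sets.
\end{proof}

\section{Tools from complex analysis}\label{sec:tools}

\subsection{Jensen's formula}

Let $V$ be real. For large $|\lambda|$, set $u_V(\lambda)=\log|s_V(\lambda)|$ if $\Im\lambda\geq0$, and $u_V(\lambda)=0$ otherwise. Since $|s_V|=1$ on the real axis, we have, outside a bounded set,
\begin{equation}\label{eq:riesz}
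\Delta u_V=2\pi\sum_j\delta_{\overline{\lambda_j}}+\rho_V(x)\,dx,\qquad|\rho_V(x)|\leq C_V|x|^{d-2}.
\end{equation}
Here the $\lambda_j$ are the resonances, and the last measure is carried by $\R$. Its density is the normal derivative of $\log|s_V|$, which is bounded by Lemma \ref{lem:apriori}. Green's formula in an annulus then gives the following form of Jensen's formula (compare \cite{St}):
$$\int_0^\pi\log|s_V(te^{i\theta})|\,d\theta=2\pi\int_1^t\frac{N_V(u)}u\,du+O_V(t^{d-1}).$$
We will work with the averages
$$I_V(r):=r^{-d-2}\int_{\mathcal A_r}\log|s_V|,\qquad\mathcal A_r=\{\lambda:\ r\leq|\lambda|\leq3r,\ \Im\lambda\geq0\},$$
where the integral is with respect to area. Thus
$$I_V(r)=2\pi r^{-d-2}\int_r^{3r}\Big(\int_1^t\frac{N_V(u)}u\,du\Big)t\,dt+O_V(1/r).$$
In particular, $I_V(r)\geq-1$ for large $r$, and
\begin{equation}\label{eq:osc}
\limsup_{r\to+\infty}I_V(r)-\liminf_{r\to+\infty}I_V(r)\leq C\Big(\limsup_{r\to+\infty}\frac{N_V(r)}{r^d}-\liminf_{r\to+\infty}\frac{N_V(r)}{r^d}\Big).
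\end{equation}

For fixed $r\geq2r_*$, the map $V\mapsto I_V(r)$ is continuous on the set of real potentials with $\|V\|_\infty\leq r^{1/2}$. Indeed, $s_V$ is holomorphic near $\mathcal A_r$, depends continuously on $V$, and does not vanish identically. Hence $\log|s_V|$ depends continuously on $V$ in $L^1(\mathcal A_r)$.

\subsection{Consequences of compactness and of Harnack's inequality}

\begin{lemma}\label{lem:small}
For all $M,\varepsilon>0$ there is $\nu'>0$ with the following property. Let $v\leq M$ be subharmonic in the unit disk and zero in its lower half. If the total mass of $\Delta v$ is at most $\nu'$, then $v\leq\varepsilon$ on $\{|z|\leq1/2\}$.
\end{lemma}

\begin{proof}
Otherwise, take counterexamples $v_n$ with masses tending to zero. By \cite[Theorem 4.1.9]{Ho}, a subsequence converges in $L^1_{\mathrm{loc}}$. The limit is harmonic and vanishes on a half-disk, so it is zero. The same theorem gives $\limsup_n\sup_{|z|\leq1/2}v_n\leq0$ along the subsequence, a contradiction.
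\end{proof}

\begin{lemma}\label{lem:harnack}
Let $0<\eta\leq1$, and let $\varrho$ be large. If $f$ is holomorphic in $\{|t|<\varrho\}$ and $|f|\leq1$, then for $t_0\in\{0,1\}$,
$$\frac1\eta\int_0^\eta\log\frac1{|f(t)|}\,dt\leq\Big(1+\frac{C_\eta}{\log\varrho}\Big)\log\frac1{|f(t_0)|}.$$
\end{lemma}

\begin{proof}
We may assume that $f\not\equiv0$. Factoring out its Blaschke product, we write $\log(1/|f|)$ as the sum of a non-negative harmonic function and of the Green functions
$$\Gamma_\zeta(t)=\log\Big|\frac{\varrho^2-t\overline\zeta}{\varrho(t-\zeta)}\Big|$$
of its zeros $\zeta$. It suffices to prove the inequality for each term.

The first term, and the $\Gamma_\zeta$ with $|\zeta|\geq\sqrt\varrho$, are non-negative and harmonic for $|t|<\sqrt\varrho$. For them, Harnack's inequality gives the result with the factor $1+O(\varrho^{-1/2})$.

If $|\zeta|<\sqrt\varrho$, then $\Gamma_\zeta(t)=\log\varrho-\log|t-\zeta|+O(1)$ on $[0,1]$. Hence
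$$\Gamma_\zeta(t_0)\geq\log\frac{\varrho}{1+|\zeta|}-C\geq\frac13\log\varrho,\qquad\frac1\eta\int_0^\eta\Gamma_\zeta(t)\,dt\leq\log\frac\varrho{1+|\zeta|}+C_\eta,$$
and the result follows.
\end{proof}

\section{Proof of Proposition \ref{prop:points}}\label{sec:points}

We fix $h$ and let $r\to+\infty$. All estimates are uniform in $\mu$. For $x\in A$ and $y\in B$, we have $0.98\ell\leq|x-y|\leq1.02\ell$. Both disks have diameter $0.02\ell$, and lie within distance $0.51\ell$ of the point $o=(p_A+p_B)/2$.

\textbf{Step 1: A non-degenerate configuration at a real frequency.}
Let $\mathsf G:L^2(B)\to L^2(A)$ have kernel $\mu^{-(d-3)/2}R_0(-\mu,x,y)$. By (\ref{eq:kernel}), $\|\mathsf G\|_{\mathrm{HS}}^2\geq c$.

Near $A\times B$, the vector $x-y$ is transversal to both hyperplanes, so the mixed Hessian of the phase $|x-y|$ is invertible. H\"ormander's theorem \cite{Ho73} states that an oscillatory integral operator on $\R^n$ with such a phase, a smooth compactly supported amplitude and a large parameter $\mu$ has norm $O(\mu^{-n/2})$ on $L^2$. Thus $\|\mathsf G\|^2\leq Cr^{1-d}$.

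Let $\sigma_j$ be the singular values of $\mathsf G$, and let $m=\lfloor c'r^{d-1}\rfloor$, with $c'>0$ small and depending only on $d$. Then
\begin{align*}
\frac1{m!}\int_{A^m}\int_{B^m}|\det(\mathsf G(x_i,y_j))|^2\,dy\,dx
&=\sum_{j_1,\dots,j_m\text{ distinct}}\sigma_{j_1}^2\cdots\sigma_{j_m}^2\\
&\geq\big(\|\mathsf G\|_{\mathrm{HS}}^2-m\|\mathsf G\|^2\big)^m\geq(c/2)^m.
\end{align*}
So there are points $x_1,\dots,x_m\in A$ and $y_1,\dots,y_m\in B$ such that the matrix
$$G(\lambda):=\big(R_0(-\lambda,x_i,y_j)\big)_{1\leq i,j\leq m}$$
satisfies $\log|\det G(\mu)|\geq-Cm$.

\textbf{Step 2: Moving to a complex frequency.}
The function $\gamma=\log|\det G|$ is subharmonic on $\C$. For $|\lambda|\leq3r$, (\ref{eq:kernel}) gives
\begin{equation}\label{eq:gamma}
\gamma(\lambda)\leq Cm\log r+\begin{cases}0.98\,\ell m\Im\lambda&\text{if }\Im\lambda\leq0,\\1.02\,\ell m\Im\lambda&\text{if }\Im\lambda\geq0.\end{cases}
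\end{equation}
Apply Jensen's inequality on the circle $\lambda=\mu+hre^{i\theta}$. By Step 1, and the first case of (\ref{eq:gamma}) on the lower half of the circle,
$$\int_0^\pi\big(\gamma(\lambda)-0.75\,\ell m\Im\lambda\big)\,d\theta\geq2\cdot0.23\,\ell mhr-Cm\log r.$$
Hence there is a point $\lambda_0$ on the upper half of the circle such that, with $b=\Im\lambda_0$,
$$\gamma(\lambda_0)-0.75\,\ell mb\geq0.146\,\ell mhr\geq mhr/10.$$
The second case of (\ref{eq:gamma}) then forces $b\geq hr/2$ for large $r$. From now on $\lambda=\lambda_0$, and we set $\alpha=e^{-0.75\ell b}$. We have shown that
\begin{equation}\label{eq:bigdet}
\log|\det(\alpha G)|\geq mhr/10.
\end{equation}

\textbf{Step 3: Selecting a well conditioned block.}
We use the maximal volume principle of linear algebra \cite{GT}. Among all minors of $\alpha G/(8m)$, of all sizes, choose one of maximal modulus. The empty minor, equal to one, is allowed, but by (\ref{eq:bigdet}) it is not maximal. Let $G_0$ be the corresponding submatrix of $G$, and let $l\leq m$ be its size.

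By Cramer's rule and maximality, the entries of $(\alpha G_0/(8m))^{-1}$ have modulus at most one. Therefore
\begin{equation}\label{eq:block}
\|(\alpha G_0)^{-1}\|\leq\frac18,\qquad\log|\det(\alpha G_0)|\geq\frac{mhr}{10}-m\log(8m).
\end{equation}
Let $z_1,\dots,z_l\in A$ and $z_{l+1},\dots,z_{2l}\in B$ be the points which index the rows and the columns of $G_0$.

\textbf{Step 4: The network of point scatterers.}
Define $X:\C^{2l}\to L^2(\Sp)$ and $Y:L^2(\Sp)\to\C^{2l}$ by
$$(Xv)(\omega)=a_d\lambda^{d-2}\sum_jv_je^{-i\lambda\omega\cdot(z_j-o)},\qquad(Yf)_j=\int_{\Sp}e^{i\lambda\omega\cdot(z_j-o)}f(\omega)\,d\omega.$$
Both have norm at most $e^{0.51\ell b+o(r)}$. Our reference operator is $\mathrm{Id}+F$, with $F=\alpha XY$.

The entries of $YX$ are $a_d\lambda^{d-2}\int_{\Sp}e^{i\lambda\omega\cdot(z_i-z_j)}d\omega$. If $z_i$ and $z_j$ lie in the same disk, this is at most $e^{0.02\ell b+o(r)}$ in modulus. Otherwise, by (\ref{eq:stone}), it differs from $R_0(-\lambda,z_i,z_j)$ by $R_0(\lambda,z_i,z_j)$, which is polynomially bounded in $r$. So, for large $r$,
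$$\mathrm{Id}+\alpha YX=\begin{pmatrix}0&\alpha G_0\\\alpha G_0^T&0\end{pmatrix}+H,\qquad\|H\|\leq2.$$
By (\ref{eq:block}), this matrix has an inverse of norm at most one, and
\begin{equation}\label{eq:detF}
|\det(\mathrm{Id}+F)|=|\det(\mathrm{Id}+\alpha YX)|\geq(3/4)^{2l}\,|\det(\alpha G_0)|^2.
\end{equation}
The identity $(\mathrm{Id}+F)^{-1}=\mathrm{Id}-\alpha X(\mathrm{Id}+\alpha YX)^{-1}Y$ also gives
\begin{equation}\label{eq:invF}
\|(\mathrm{Id}+F)^{-1}\|\leq e^{0.27\ell b+o(r)}.
\end{equation}

\textbf{Step 5: A smooth potential which imitates the network.}
Fix a real $\psi\in C_c^\infty(B(0,1))$ of integral one. Let $\epsilon=r^{-2}$ and $n=\lceil r/\sqrt{\log r}\,\rceil$, and put
$$\phi(x)=\sum_{j=1}^n(-1)^{j+1}\binom nj(j\epsilon)^{-d}\psi\Big(\frac x{j\epsilon}\Big),\qquad W=\alpha\sum_{j=1}^{2l}\phi(\cdot-z_j).$$
The function $\phi$ is supported in $B(0,1/r)$, and $\|\phi\|_{C^k}\leq C_k2^nr^{2(d+k)}=e^{o(r)}$ for each $k$. So $\|W\|_{C^k}\leq\alpha e^{o(r)}$. Since $0.75\,\ell b\geq0.26\,hr$, the potential $W$ has the required support and size. Moreover, the binomial formula gives
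\begin{equation}\label{eq:phihat}
1-\widehat\phi(\xi)=\int(1-e^{-i\epsilon x\cdot\xi})^n\psi(x)\,dx\qquad(\xi\in\C^d).
\end{equation}

Conjugating $S_W$ by the multiplication by $e^{i\lambda\omega\cdot o}$ does not change its determinant. It replaces $x$ by $x-o$ in the kernels of $E_\pm$. Write the conjugated operator as $\mathrm{Id}+F+F_1+F_2$, where $F_2$ is the contribution of $T_W-W$ to (\ref{eq:S}). The operator $T_W-W$ is localized on both sides to the support of $W$, where $E_\pm$ now have Hilbert--Schmidt norm at most $e^{0.51\ell b+o(r)}$. By (\ref{eq:born}),
$$\|F_2\|_1\leq\alpha^2e^{1.02\ell b+o(r)}=e^{-0.48\ell b+o(r)}.$$

The kernel of $F_1$ is
$$\alpha\,a_d\lambda^{d-2}\sum_je^{-i\lambda\omega\cdot(z_j-o)}\Big(\widehat\phi\big(\lambda(\omega-\omega')\big)-1\Big)e^{i\lambda\omega'\cdot(z_j-o)}.$$
For $|x|\leq1$, let $f(\omega)=e^{-i\epsilon\lambda x\cdot\omega}$ and $g(\omega')=e^{i\epsilon\lambda x\cdot\omega'}$. Both are $1+O(1/r)$. Expanding
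$$(1-fg)^n=\big((1-f)+f(1-g)\big)^n$$
gives $2^n$ kernels of rank one, each bounded by $(C/r)^n$. By (\ref{eq:phihat}), we obtain $\|F_1\|_1\leq e^{Cr}(C/r)^n$. This decays faster than any exponential, because $n\log r\geq r\sqrt{\log r}$.

Combining these bounds with (\ref{eq:invF}), we find
$$\|(\mathrm{Id}+F)^{-1}(F_1+F_2)\|_1\leq e^{-0.21\ell b+o(r)}\longrightarrow0.$$
The relative determinant $s_W(\lambda_0)/\det(\mathrm{Id}+F)$ therefore tends to one. By (\ref{eq:block}) and (\ref{eq:detF}),
$$\log|s_W(\lambda_0)|\geq mhr/5-Cm\log r\geq c_0hr^d$$
for large $r$, with $c_0=c'/10$.\qed

\section{Proof of Theorem \ref{th:crit}}\label{sec:proof}

Set $h=\vartheta/16$ and $\kappa=\pi c_0h^3/16$. The theorem will follow from the next lemma, which says that a small perturbation can increase $I_V(r)$ by a fixed amount.

\begin{tcolorbox}
\begin{lemma}\label{lem:jump}
Suppose that Hypothesis \ref{hyp} holds with $\nu\leq\nu_0$, where $\nu_0$ is small and depends only on $d$. Let $V\in\mathcal D$. If $\cX=\mathcal V^+(K)$, assume also that $V>0$ on $A\cup B$. Then, for every neighbourhood $\mathcal U$ of $V$ in $\cX$ and all large $r$, there is $V'\in\mathcal U$ such that
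$$I_{V'}(r)\geq I_V(r)+\kappa.$$
\end{lemma}
\end{tcolorbox}

\begin{proof}
\textbf{Step 1: A region where $s_V$ is small.}
There are at least $1/(8h)$ disjoint disks $D(\mu,4hr)$ with centres in $[3r/2,5r/2]$. Their upper halves lie in the complex conjugate of $\Lambda_{r,\vartheta}$. By Hypothesis \ref{hyp}, one of these upper halves contains at most $8h\nu r^d$ zeros of $s_V$. Fix the corresponding $\mu$, and define, for $|z|<1$,
$$v(z)=\frac1{hr^d}\Big(u_V(\lambda)+C_Vr^{d-2}\max(\Im\lambda,0)\Big),\qquad\lambda=\mu+4hrz.$$
By (\ref{eq:riesz}), $v$ is subharmonic if $C_V$ is large enough, and the mass of $\Delta v$ is at most $16\pi\nu+o(1)$. The function $v$ vanishes on the lower half-disk. By (\ref{eq:apriori}), for large $r$ it is bounded above by a constant depending only on $d$.

We apply Lemma \ref{lem:small} with $\varepsilon=c_0/2$. If $\nu_0$ is small enough in terms of $d$, then for large $r$,
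\begin{equation}\label{eq:Vsmall}
\log|s_V(\lambda)|\leq\frac{c_0}2hr^d\qquad\text{for }|\lambda-\mu|\leq2hr,\ \Im\lambda\geq0.
\end{equation}

\textbf{Step 2: A potential whose determinant is larger there.}
Let $W$ and $\lambda_0$ be given by Proposition \ref{prop:points} for this $\mu$. The disk $D(\lambda_0,hr/2)$ lies in $\mathcal A_r$, and in the region where (\ref{eq:Vsmall}) holds. By subharmonicity, the mean of $\log|s_W|$ over this disk is at least $c_0hr^d$. Its area is $\pi h^2r^2/4$. Hence the function $U=\max(\log|s_V|,\log|s_W|)$ satisfies
\begin{equation}\label{eq:max}
r^{-d-2}\int_{\mathcal A_r}U\geq I_V(r)+2\kappa.
\end{equation}

\textbf{Step 3: Interpolating between the two potentials.}
Put $V^t=(1-t)V+tW$. As $r\to+\infty$, the potential $W$ tends to zero in $\mathcal V(K)$, and its support shrinks to $A\cup B$. So there is $\eta\in(0,1/2]$, independent of $r$, such that $V^t\in\mathcal U$ for all $t\in[0,\eta]$ and all large $r$. When $\cX=\mathcal V^+(K)$, we use here that $V>0$ on $A\cup B$, which ensures that $V^t\geq0$.

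For $\lambda\in\mathcal A_r$ and complex $t$ with $|t|<r^{1/3}$, the pair $(\lambda,V^t)$ satisfies (\ref{eq:range}) when $r$ is large. Thus $t\mapsto s_{V^t}(\lambda)$ is holomorphic in this disk, and bounded by $e^{Cr^d}$ thanks to (\ref{eq:apriori}). We apply Lemma \ref{lem:harnack} to $e^{-Cr^d}s_{V^t}(\lambda)$, with $t_0=0$ and with $t_0=1$. This gives
$$\frac1\eta\int_0^\eta\log|s_{V^t}(\lambda)|\,dt\geq U(\lambda)-\frac{C_\eta}{\log r}\big(Cr^d-U(\lambda)\big).$$
Integrate over $\mathcal A_r$, and use (\ref{eq:max}) together with $I_V(r)\geq-1$. We obtain
$$\frac1\eta\int_0^\eta I_{V^t}(r)\,dt\geq I_V(r)+2\kappa-\frac{C_\eta}{\log r}.$$
For large $r$, we may therefore take $V'=V^t$ for some $t\in[0,\eta]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:crit}]
For an integer $n\geq2r_*$, let
$$\mathcal F_n=\Big\{V\in\cX:\ \|V\|_\infty\leq n^{1/2},\ \ |I_V(r)-I_V(r')|\leq\kappa/4\ \text{ for all }r,r'\geq n\Big\}.$$
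This set is closed, by the continuity of $V\mapsto I_V(r)$. We claim that its interior is empty.

Suppose not, and choose $V\in\mathcal D$ in the interior. If $\cX=\mathcal V^+(K)$, we may take $V>0$ on $A\cup B$, since this condition is open and dense in $\cX$. Let $\mathcal U\subset\mathcal F_n$ be a neighbourhood of $V$ on which $|I_{V'}(n)-I_V(n)|\leq\kappa/4$. Then
$$|I_{V'}(r)-I_V(r)|\leq3\kappa/4\qquad\text{for all }V'\in\mathcal U\text{ and }r\geq n,$$
which contradicts Lemma \ref{lem:jump}.

The complement of $\bigcup_n\mathcal F_n$ is thus residual in $\cX$. Every $V$ in this complement satisfies $\limsup I_V-\liminf I_V\geq\kappa/4$. Since $\kappa=c\vartheta^3$, the theorem follows from (\ref{eq:osc}).
\end{proof}

\end{document}
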